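\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SAW}{\mathsf{SAW}}
\newcommand{\SAB}{\mathsf{SAB}}
\newcommand{\iSAB}{\mathsf{iSAB}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dep}{dep}

\begin{document}

\title[Polynomial sub-ballisticity of self-avoiding walk]{Polynomial sub-ballisticity of self-avoiding walk\\ on $\Z^d$ for $d\geq 3$}
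\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $d\geq3$ there is $\delta>0$ such that a uniform $n$-step self-avoiding walk on $\Z^d$ stays within distance $n^{1-\delta}$ of the origin with very high probability. More precisely, the probability of reaching distance $vn$ decays exponentially in $n$ at a rate that is polynomial in $v$. This answers a question of Duminil-Copin and Hammond in dimensions three and four, where the best previous bound on the displacement, due to Arik\"ok, Panagiotis, Pischke and Powell, was $n/\exp(c\log^*n)$. It follows that the critical partition function of bridges decays polynomially on average. On $\Z^2$ a separate argument gives the weaker bound $Cn/(\log n)^{1/7}$ on the displacement. The main tool is a surgery that exchanges sections of two walks and needs no renewal points.
\end{abstract}

\maketitle

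\section{Introduction}

A walk on a graph is \emph{self-avoiding} if no vertex occurs in it twice. Such walks are the basic lattice model of a linear polymer; see \cite{MS} for a general account. This article concerns the \emph{displacement} of a uniformly chosen self-avoiding walk on $\Z^d$. We prove that for $d\geq 3$ the displacement is smaller than the length by a power of the length.

\subsection{Background: Self-avoiding walks in $\Z^d$}

Let $\SAW_n$ be the set of $n$-step self-avoiding walks from the origin, $c_n$ its cardinality and $\PP_{\SAW_n}$ the uniform law on it. The \emph{connective constant} is $\mu=\lim_n c_n^{1/n}$. Submultiplicativity and the unfolding argument of Hammersley and Welsh \cite{HW} give $\mu^n\leq c_n\leq e^{C\sqrt n}\mu^n$. Improvements of the upper bound can be found in \cite{DCGHM,Hutchcroft,Lu} and \cite[Section 3.3]{MS}.

A typical walk is expected to reach distance $n^{\nu+o(1)}$, with $\nu=3/4$ for $d=2$, $\nu\approx0.59$ for $d=3$ and $\nu=1/2$ for $d\geq4$. Hara and Slade \cite{HS} proved diffusive behaviour for $d\geq5$. Duminil-Copin and Hammond \cite{DCH} proved that the displacement is $o(n)$ for all $d\geq 2$, and asked for a proof that the mean-square displacement is $o(n^{2-\varepsilon})$ for some $\varepsilon>0$ \cite[Question 1]{DCH}. More is known on the hexagonal lattice, where the parafermionic observable is available. There Krachun and Panagiotis \cite{KP} obtained the bound $O(n/\log n)$, and the exponent $3/4$ has been announced in the preprint \cite{OpenAI}.

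\subsection{Main results}

The first quantitative bound on $\Z^d$ in low dimensions is due to Arik\"ok, Panagiotis, Pischke and Powell. To state it, consider the estimate
\begin{equation}\label{eq:main}
\PP_{\SAW_n}\Big(\max_{0\leq k\leq n}\|\gamma_k\|\geq vn\Big)\leq e^{-n/T(v)}\qquad\text{for all $v\in(0,1]$ and $n\geq C\,T(v)^2$},
\end{equation}
where $C$ depends only on $d$.

\begin{theorem}[Theorem 1.2 of \cite{APPP}]
For $d\geq2$, \eqref{eq:main} holds with $T(v)$ a tower of exponentials of height $O(\log(2/v))$.
\end{theorem}

This bounds the displacement by $n/\exp(c\log^*n)$. Our main result replaces the tower by a polynomial.

\begin{theorem}[Main result]\label{thm:main}
For every $d\geq3$ there are $A,C<\infty$ such that \eqref{eq:main} holds with $T(v)=Cv^{-A}$.
\end{theorem}

\begin{corollary}\label{cor:main}
For every $d\geq3$ there is $\delta>0$ such that, for all large $n$,
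\[
\PP_{\SAW_n}\Big(\max_{0\leq k\leq n}\|\gamma_k\|\geq n^{1-\delta}\Big)\leq e^{-n^{2/3}}
\qquad\text{and}\qquad \EE_{\SAW_n}\|\gamma_n\|^2\leq 2n^{2-2\delta}.
\]
\end{corollary}

This settles Question 1 of \cite{DCH} for $d=3$ and $d=4$. The exponent $\delta$ can be computed from the proof, but it is extremely small. We have not been able to obtain a power saving for $d=2$, where we prove the following.

\begin{theorem}\label{thm:plane}
For $d=2$, \eqref{eq:main} holds with $T(v)=\exp(Cv^{-7})$. In particular, for large $n$ the walk stays within distance $Cn/(\log n)^{1/7}$ of the origin with probability at least $1-e^{-n^{2/3}}$.
\end{theorem}

Let $b_k$ be the number of $k$-step bridges. The Ces\`aro means of $b_k\mu^{-k}$ were bounded by $C/\log\log T$ in \cite[Theorem 1.4]{APPP}. We improve this as well.

\begin{theorem}\label{thm:bridges}
There are $c,C>0$, depending on $d$, such that for all $T\geq2$,
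\[
\frac1T\sum_{k=1}^Tb_k\mu^{-k}\leq\begin{cases}CT^{-c}&\text{if }d\geq3,\\ C(\log T)^{-1/7}&\text{if }d=2.\end{cases}
\]
\end{theorem}

\subsection{Overview of the proof}

We work with the free energy of a walk pulled by a force $f\geq 0$ along the first coordinate $x$ (see \cite{IV} for background),
\[
\lambda(f)=\lim_{m\to\infty}\frac1m\log\sum_{\omega\in\SAW_m}\mu^{-m}e^{fx(\omega_m)}.
\]
In Section \ref{sec:deduce} we deduce the results above from the next two theorems.

\begin{theorem}\label{thm:free}
For $d\geq3$ there is $\varepsilon>0$ such that $\lambda(f)\leq f^{1+\varepsilon}$ for all small $f>0$.
\end{theorem}

\begin{theorem}\label{thm:free2}
For $d=2$ we have $\lambda(f)\leq Cf(\log(1/f))^{-1/7}$ for all small $f>0$.
\end{theorem}

Theorem \ref{thm:free} is proved by contradiction in Section \ref{sec:high}. In this sketch, $o(1)$ denotes an exponent that tends to $0$ with $\varepsilon$. If $\lambda(f)>f^{1+\varepsilon}$, then the pulled walk often advances by $n^{1-o(1)}$ in a window of $n\approx1/f$ steps. On the other hand, moving its endpoint by $O(n)$ changes its weight only by a bounded factor.

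The stickbreak operation of \cite{DCH} exploits such a situation by rotating a section of the walk between two special renewal points. Creating renewal points is expensive, and it is responsible for the tower in \cite{APPP}. We instead take two walks, cut each at two places that need not be renewal points, and exchange the middle sections after a quarter turn. The result need not be self-avoiding. However, two planar paths of length $n$ whose relative position is spread over $n^{2-o(1)}$ values meet only $n^{o(1)}$ times on average. Applied to planar projections, this shows that a shift of size $n^{o(1)}$ in a third direction removes all intersections. We realise the shift by inserting small polygons and bridges, at a cost that is polynomial in its size. The way in which polygons are slid into contact with a walk goes back to Madras \cite{Madras} and to the polygon insertion of \cite{DCGHM}.

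There are $n^{4-o(1)}$ ways to choose the four places. A path of nearly maximal speed has many points around which it is nearly straight at most scales, a principle familiar from \cite{AB,BJ}. We operate near such points, so that the surgery leaves a right angle visible at most scales. One of the four places can then be nearly recovered from the other three. This step is a multiscale counterpart of the uniqueness of the stickbreak point in \cite[Section 5.2]{APPP}. Each outcome thus has at most $n^{3+o(1)}$ preimages, and the outcomes weigh more than all pairs of walks together, which is absurd.

Theorem \ref{thm:free2} is proved in Section \ref{sec:plane}. It uses the zigzag unfolding of \cite{DCH}, along both an axis and a diagonal, to show that the speed drops by a constant factor when $f$ is replaced by $f^4$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and definition of the model}

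We write $x,y,z$ for the first three coordinates, $e_1,e_2,e_3$ for the corresponding unit vectors, and $[a;b]$ for $[a,b]\cap\Z$. A walk $\omega=(\omega_0,\dots,\omega_m)$ has length $|\omega|=m$ and displacement $\Delta\omega=\omega_m-\omega_0$. We put $x_a=x(\omega_a)$ and $\omega[a,b]=(\omega_a,\dots,\omega_b)$. Walks are counted up to translation, and $\circ$ denotes concatenation. A \emph{polygon} is a cycle of $\Z^d$. Constants $c,C$ depend only on $d$, unless they carry a subscript, and may change from line to line.

\subsection{Bridges and renewal theory}

A \emph{bridge} is a self-avoiding walk with $x_0<x_a\leq x_m$ for all $a\in[1;m]$, and its \emph{span} is $x_m-x_0$. Let $\SAB_m$ be the set of $m$-step bridges. A nonempty bridge is \emph{irreducible} if it is not a concatenation of two nonempty bridges. Every bridge factors uniquely into irreducible ones, whose set we denote by $\iSAB$.

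For a linear form $\phi$, let
\[
\Lambda(\phi)=\lim_{m\to\infty}\frac1m\log\sum_{\omega\in\SAW_m}\mu^{-m}e^{\phi(\Delta\omega)} .
\]
The sums over walks are submultiplicative and those over bridges are supermultiplicative. Hence the limit exists and
\begin{equation}\label{eq:fekete}
\sum_{\omega\in\SAB_m}\mu^{-m}e^{\phi(\Delta\omega)}\leq e^{m\Lambda(\phi)}\leq\sum_{\omega\in\SAW_m}\mu^{-m}e^{\phi(\Delta\omega)}.
\end{equation}
In particular $b_m\leq\mu^m$. The function $\Lambda$ is convex, invariant under lattice symmetries, and zero at $0$. So $\lambda(f)=\Lambda(fx)$ lies in $[0,f]$, and $\lambda(f)/f$ is nondecreasing.

We need the Hammersley--Welsh unfolding \cite{HW}, \cite[Section 3.1]{MS} in the following form.

\begin{proposition}\label{prop:HW}
For $m\geq1$ there is an at most $e^{C\sqrt m}$-to-one map $\SAW_m\to\SAB_{m+1}$ such that the image of $\omega$ has span at least $\max_ax_a-\min_ax_a$, and its displacement in each other coordinate differs from that of $\omega$ by at most $1$.
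\end{proposition}

\begin{proof}
Split $\omega$ at the last minimum of $x$. Reverse the first part, negate its other coordinates, and prepend a step that increases $x$. Each part now has $x$ strictly above its initial value at all positive times. Cut each part at its last maximum, then at the last minimum of the remainder, and so on, and reflect the descending pieces. This gives a bridge whose span is at least the range of $x$ on that part. The part can be recovered from the spans of the pieces, which form a partition of an integer at most $m+1$. There are at most $e^{C\sqrt m}$ such partitions. Finally, concatenate the two bridges.
\end{proof}

The next lemma is a standard tilted form of Kesten's relation \cite{Kesten}.

\begin{lemma}\label{lem:kesten}
Let $\phi$ be a linear form with nonnegative coefficient of $x$. Then $\Lambda(\phi)\leq\tau$ if and only if
$I(\tau):=\sum_{\gamma\in\iSAB}\mu^{-|\gamma|}e^{-\tau|\gamma|+\phi(\Delta\gamma)}\leq1$.
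\end{lemma}

\begin{proof}
The corresponding sum over all bridges is $\sum_{j\geq0}I(\tau)^j$. By \eqref{eq:fekete} and Proposition \ref{prop:HW}, it is finite for $\tau>\Lambda(\phi)$ and infinite for $\tau<\Lambda(\phi)$. The claim follows from monotone convergence, since $I$ is strictly decreasing where it is finite.
\end{proof}

For $f>0$ and $\tau>\lambda(f)$, define the \emph{weight} of a self-avoiding walk, and the total weight of walks with a marked time, by
\[
W(\omega)=\mu^{-|\omega|}e^{-\tau|\omega|+fx(\Delta\omega)},\qquad \cZ=\sum_\omega(|\omega|+1)W(\omega).
\]
The weight of a set of walks, or of marked walks, is the sum of $W$ over it. By \eqref{eq:fekete}, $\cZ$ is finite and tends to infinity as $\tau\downarrow\lambda(f)$. Let $B(h)$ be the weight of the bridges of span $h$. For $h\geq1$ we have $B(h)^j\leq B(jh)\leq\cZ$ for all $j$, and $B(0)=1$. Therefore
\begin{equation}\label{eq:B}
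B(h)\leq1\qquad\text{for all }h\geq0 .
\end{equation}

\subsection{Zigzags}

A \emph{cut} of $\omega$ is a pair of times $i\leq j$ such that
\[
x_a\leq x_i\ \text{ for }a\leq i,\qquad x_j\leq x_a<x_i\ \text{ for }i<a\leq j,\qquad x_a>x_j\ \text{ for }a>j.
\]
It has \emph{depth} $x_i-x_j$ and \emph{covers} the levels in $[x_j;x_i]$. If $i=j$ we call $i$ a \emph{renewal time}. If $i<j$ we call the cut a \emph{zigzag}, following \cite{DCH}. The piece $\omega[i,j]$ is the mirror image of a bridge. If $(i',j')$ is a cut with $i'\geq j$, then $\omega[j,i']$ is a bridge.

Distinct zigzags occupy disjoint time intervals. Indeed, $i\leq i'\leq j$ forces $x_{i'}=x_i$, hence $i'=i$ and then $j'=j$. We may therefore \emph{unfold} any set of zigzags of a bridge by reflecting the pieces $\omega[i,j]$. The result is a bridge whose span has grown by twice the sum of their depths.

For a level $r$ visited by $\omega$, put
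\[
\dep(r)=\max\{x_i-x_j:\ i\leq j,\ x_j\leq r\leq x_i\}.
\]
Among the maximising pairs take the largest $j$, and then the largest $i$. This pair is a cut of depth $\dep(r)$ that covers $r$. We call it the \emph{cut at $r$}.

\section{Explicit bound on the displacement of self-avoiding walk}\label{sec:deduce}

In this section we assume Theorems \ref{thm:free} and \ref{thm:free2}.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:plane} and Corollary \ref{cor:main}]
If the walk reaches distance $vn$, then some coordinate has range at least $vn/\sqrt d$. By symmetry, Proposition \ref{prop:HW}, \eqref{eq:fekete} and $c_n\geq\mu^n$, this has probability at most
\[
d\mu\exp\big(C\sqrt n+(n+1)\lambda(f)-fvn/\sqrt d\big)
\]
for every $f>0$. We take $f=cv^{1/\varepsilon}$ if $d\geq3$ and $f=\exp(-Cv^{-7})$ if $d=2$, so that $\lambda(f)\leq fv/(4\sqrt d)$. For any $T\geq4\sqrt d/(fv)$, the probability is then at most $\exp(C'\sqrt n-2n/T)$, which is at most $e^{-n/T}$ once $n\geq(C'T)^2$. This proves \eqref{eq:main} in both cases. For the remaining assertions take $v=n^{-1/(4A)}$ or $v=C(\log n)^{-1/7}$ respectively, so that $T(v)=O(n^{1/4})$.
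\end{proof}

The passage from sub-ballisticity to the generating function of bridges is as in \cite{Hutchcroft}.

\begin{proof}[Proof of Theorem \ref{thm:bridges}]
We may assume that $T$ is large. Take $f=(2T)^{-1/(1+\varepsilon)}$ if $d\geq3$ and $f=c(\log T)^{1/7}/T$ if $d=2$. Then $\lambda(f)<1/T$, and \eqref{eq:B} with $\tau=1/T$ gives
\[
\sum_{k=1}^Tb_k\mu^{-k}\leq e\sum_{k\geq1}b_k\mu^{-k}e^{-k/T}=e\sum_{h\geq1}B(h)e^{-fh}\leq e/f.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:free}}\label{sec:high}

Throughout this section $d\geq3$, $f$ is small, and we work under the assumption
\begin{equation}\label{eq:H}
\lambda(f)\geq f/N,\qquad\text{where }1\leq N\leq1/f.
\end{equation}
We will reach a contradiction for $N=f^{-\varepsilon}$.

\subsection{Polynomial lower bounds for polygons and spacers}

Put $D=\lceil10f^{-1}\log(1/f)\rceil$. Let $\mathcal H^-$ be the set of self-avoiding walks that end at a maximum of $x$, and $\mathcal H^+$ the set of those with $x_a>x_0$ for all $a\geq1$. Concatenating one of each gives a self-avoiding walk with a marked time, so
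\begin{equation}\label{eq:HH}
W(\mathcal H^-)W(\mathcal H^+)\leq\cZ .
\end{equation}

\begin{lemma}\label{lem:levels}
Assume \eqref{eq:H} and fix an integer $M\geq0$. For all $\tau>\lambda(f)$ close enough to $\lambda(f)$:
\begin{enumerate}
\item the pairs $(\omega,r)$ with $r\in[M;x(\Delta\omega)-M]$ have weight at least $\cZ/(2N)$;
\item the pairs $(\omega,r)$, with $r$ a visited level and $\dep(r)\geq D$, have weight at most $f^{10}\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
A walk of length $m$ with $x(\Delta\omega)\leq3m/(4N)$ has weight at most $\mu^{-m}e^{-\lambda(f)m/4}$. The contribution of these walks to $\cZ$ stays bounded as $\tau\downarrow\lambda(f)$. All but finitely many of the other walks satisfy $x(\Delta\omega)-2M\geq2(m+1)/(3N)$. Since $\cZ\to\infty$, (1) follows.

A cut of depth $H$ factors $\omega$ into a walk in $\mathcal H^-$, a mirrored bridge of span $H$, and a walk in $\mathcal H^+$. The mirrored bridges of span $H$ have weight $e^{-2fH}B(H)$. By \eqref{eq:B} and \eqref{eq:HH}, the weight in (2) is at most $\cZ\sum_{H\geq D}(H+1)e^{-2fH}\leq f^{10}\cZ$.
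\end{proof}

\begin{lemma}\label{lem:polygons}
Assume \eqref{eq:H}, and let $w$ be an integer with $\max(N,C)\leq w\leq1/f$. For some $m\leq CNw\log w$ there are, up to translation, at least $\mu^mw^{-C}$ polygons of length $m$ on which $x$ has range at least $w$.
\end{lemma}

\begin{proof}
Since $\lambda(f)/f$ is nondecreasing, \eqref{eq:H} also holds with $1/w$ in place of $f$. We may thus assume that $f=1/w$.

By Lemma \ref{lem:levels}, the pairs $(\omega,r)$ for which $r$ and $r+D$ are visited levels of depth less than $D$ have weight at least $\cZ/(4N)$. Let $(i,j)$ and $(i',j')$ be the cuts at these two levels. Since $x_{i'}\geq r+D>x_i$, we have $i'>j$. So $\omega$ factors into a walk in $\mathcal H^-$, a mirrored bridge of span less than $D$, a bridge of span in $[D;3D]$, another mirrored bridge of span less than $D$, and a walk in $\mathcal H^+$. The factors leave at most $D$ choices for $r$. Hence \eqref{eq:B} and \eqref{eq:HH} give
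\[
\sum_{h=D}^{3D}B(h)\geq\frac1{4ND^3}\geq f^5 .
\]
A bridge of length $\ell$ counted on the left has weight at most $2f^{-30}\mu^{-\ell}e^{-f\ell/N}$. As $b_\ell\leq\mu^\ell$, the lengths $\ell>10ND$ contribute at most $4f^{68}$. By the pigeonhole principle, there are $\ell\leq10ND$ and $u\in\Z^d$ with $x(u)\geq D\geq w$ such that at least $\mu^\ell w^{-C}$ bridges of length $\ell$ go from $0$ to $u$.

We now use Hammersley's construction of polygons from bridges \cite{Hammersley}, \cite[Section 3.2]{MS}. Choose a nonzero linear form $\phi$ with $\phi(u)=0$, and a unit lattice vector $e$ with $\phi(e)>0$. Let $\gamma,\gamma'$ be two of our bridges. The periodic extension of $\gamma$ is self-avoiding, and $\phi$ is periodic along it. One period, started at a maximum of $\phi$, is a translate of a walk $\tilde\gamma$ from $0$ to $u$ in $\{\phi\leq0\}$. In the same way $\gamma'$ gives a walk $\tilde\gamma'$ from $0$ to $u$ in $\{\phi\geq0\}$. Two edges join $\tilde\gamma$ and $\tilde\gamma'+e$ into a polygon of length $m=2\ell+2$ that contains $0$ and $u$. Each translation class of polygons arises from at most $2m\ell^2$ pairs $(\gamma,\gamma')$.
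\end{proof}

A \emph{spacer of height $h$} is a self-avoiding walk from $0$ to $he_3$ all of whose other vertices satisfy $0<z<h$.

\begin{lemma}\label{lem:spacers}
Assume \eqref{eq:H}, and let $S$ be an integer with $\max(N,C)\leq S\leq1/f$. There are $m'\leq CNS\log S$ and $S$ distinct heights, for each of which there are at least $\mu^{m'}S^{-C}$ spacers of length $m'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:polygons} with $w=S$, exchange $x$ and $z$, and use the pigeonhole principle. We find $\ell\leq CNS\log S$, $H\geq S$, and at least $\mu^\ell S^{-C}$ polygons of length $\ell$ on which $z$ has range exactly $H$. Fix $u\in[1;S]$ and two such polygons $P,P'$. Place them so that they intersect and occupy the heights $[0;H]$ and $[u;H+u]$ respectively. Move $P'$ in direction $e_1$ until they are disjoint for the first time. An edge at a height in $[u;H]$ then joins $P$ to $P'$.

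Fix a lowest vertex of $P$ and a highest vertex of $P'$. Neither lies on this edge. They are joined by two self-avoiding walks $\gamma,\gamma'$ that both use the edge and use complementary arcs of $P$ and of $P'$. Negate all coordinates of $\gamma'$ except $z$, and call the result $\bar\gamma'$. Then $e_3\circ\gamma\circ e_3\circ\bar\gamma'\circ e_3$ is a spacer of height $2(H+u)+3$ and length $m'=2\ell+5$. Together with the positions of the common edge in $\gamma$ and $\gamma'$, it determines $P$ and $P'$.
\end{proof}

\subsection{Planar paths of nearly maximal speed}

This subsection is deterministic. Fix integers $k\geq10$ and $J\geq1$, and put $K=2^k$, $L=kJ$ and $n=2^L=K^J$. Let $\zeta_0,\dots,\zeta_n\in\Z[\ii]\subset\mathbb C$ satisfy $|\zeta_{a+1}-\zeta_a|\leq1$.

For $t\in[0;n-1]$ and $i\in[0;L]$, let $I_i=[a,b]$ be the dyadic interval of length $2^{-i}n$ that contains $[t,t+1]$, and let $V_i=(\zeta_b-\zeta_a)/(b-a)$ be its \emph{velocity}. If no $V_i$ vanishes, write
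\[
V_{i+1}=V_i(1+\theta_i),\qquad a_i=\log(1+|\theta_i|).
\]
The other half of $I_i$ then has velocity $V_i(1-\theta_i)$. We call the step $t$ \emph{smooth} if no $V_i$ vanishes and
\[
\sum_{i<L}a_i\leq\frac J{kK}.
\]
For a smooth step $|V_L|=1$, and hence
\begin{equation}\label{eq:speed}
|V_i|\geq2^{-J}\qquad\text{for all }i.
\end{equation}

\begin{lemma}\label{lem:smooth}
There is $\varepsilon_0=\varepsilon_0(k)>0$ such that, if $|\zeta_n-\zeta_0|\geq n/N'$ with $N'\leq n^{\varepsilon_0}$, then at least $n/(2N')$ steps are smooth.
\end{lemma}

\begin{proof}
Choose $t$ at random by descending from $[0,n]$, each time selecting one half of the current interval with probability proportional to the modulus of its velocity. By the triangle inequality, any given $t$ has probability at most $\prod_i|V_{i+1}|/(2|V_i|)\leq N'/n$. Given $I_i$, the expectation of $\log|V_{i+1}/V_i|$ is $\Phi(\theta_i)$, where
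\[
\Phi(\theta)=\Phi(-\theta)=\frac{p\log p+q\log q}{p+q},\qquad p=|1+\theta|,\quad q=|1-\theta| .
\]
So $\EE\sum_i\Phi(\theta_i)\leq\log N'$.

By convexity, $\Phi(\theta)\geq\log\frac{p+q}2\geq\log\max(1,|\theta|)$. Moreover $\Phi(\theta)=0$ forces $p=q=1$, that is, $\theta=0$. As $\Phi$ is continuous, for every $\delta>0$ there is $C_\delta$ such that $\log(1+|\theta|)\leq\delta+C_\delta\Phi(\theta)$ for all $\theta\in\mathbb C$. Take $\delta=1/(4k^2K)$ and $\varepsilon_0=\delta/C_\delta$. Then $\EE\sum_ia_i\leq2\delta L=J/(2kK)$, and $t$ is smooth with probability at least $1/2$.
\end{proof}

Put $\ell_j=n/K^j$, and let $p_j(t)$ be the largest multiple of $\ell_j$ that is at most $t$. A \emph{pattern} $\bv$ consists of a set $\cJ\subset[0;J-1]$ that omits at most $J/k$ elements, and nonzero complex numbers $(v_j)_{j\in\cJ}$. Let $G_\bv(\zeta)$ be the set of $t\in[0;n-1]$ such that
\begin{equation}\label{eq:pattern}
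\big|\zeta_t-\zeta_{p_j(t)}-(t-p_j(t))v_j\big|\leq6|v_j|\ell_{j+1}\qquad\text{for all }j\in\cJ.
\end{equation}
It will be important that this condition involves only $\zeta_0,\dots,\zeta_t$.

\begin{lemma}\label{lem:patterns}
There is a list of at most $2^{10J}$ patterns, depending only on $k$ and $J$, such that every smooth step of every $\zeta$ belongs to $G_\bv(\zeta)$ for some $\bv$ in the list.
\end{lemma}

\begin{proof}
Let $t$ be smooth. Call $i$ \emph{calm} if $a_i+\dots+a_{i+s-1}\leq s/K$ for all $s\in[1;L-i]$. The other indices can be covered greedily by disjoint intervals, on each of which the $a_i$ have mean greater than $1/K$. So there are at most $K\sum_ia_i\leq J/k$ of them. Let $\cJ$ be the set of $j$ such that $jk$ is calm.

For $i=jk$, the interval $[p_j(t),t]$ is made up of some of the intervals $I_{i+s-1}\setminus I_{i+s}$ with $s\geq1$. The $s$th of these has length $2^{-s}\ell_j$, and its velocity differs from $V_i$ by at most $|V_i|(e^{a_i+\dots+a_{i+s-1}}-1)$. For $j\in\cJ$ it follows that
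\[
\big|\zeta_t-\zeta_{p_j(t)}-(t-p_j(t))V_{jk}\big|\leq\ell_j|V_{jk}|\sum_{s\geq1}2^{-s}(e^{s/K}-1)\leq3|V_{jk}|\ell_{j+1}.
\]

It remains to round the velocities. We have $\log|1+\theta_i|\leq a_i$ and $\sum_i\log|1+\theta_i|=-\log|V_0|\geq0$, so $\sum_i\big|\log|1+\theta_i|\big|\leq2\sum_ia_i$. Also $|\arg(1+\theta_i)|\leq\pi\min(1,|\theta_i|)\leq5a_i$. We can therefore write $V_{jk}=e^{u_j}$ for $j\in[0;J]$, where $u_J$ takes one of four values and $\sum_j|u_{j+1}-u_j|\leq7J/(kK)$. Let $g_j$ be a Gaussian integer nearest to $Ku_j$, and put $v_j=e^{g_j/K}$. Then $|V_{jk}-v_j|\leq2|v_j|/K$, and \eqref{eq:pattern} follows.

The increments $g_{j+1}-g_j$ form a vector in $\Z^{2J}$ of $\ell^1$-norm at most $3J$, and there are at most $2^{2J}\binom{5J}{2J}\leq2^{7J}$ such vectors. Including the choices of $g_J$ and $\cJ$, we get at most $4\cdot2^{8J}$ patterns.
\end{proof}

\begin{lemma}\label{lem:pairs}
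For any pattern $\bv$, any two paths $\zeta,\zeta'$ and any $u\in\Z[\ii]$, at most $2^{12J}$ pairs $(t,t')\in G_\bv(\zeta)\times G_\bv(\zeta')$ satisfy $\zeta_t-\ii\zeta'_{t'}=u$.
\end{lemma}

\begin{proof}
We reveal $(p,p')=(p_j(t),p_j(t'))$ for $j=0,\dots,J$ in turn. The first pair is $(0,0)$ and the last is $(t,t')$. If $j\in\cJ$, then \eqref{eq:pattern} gives
\[
\Big|(t-p)-\ii(t'-p')-\frac{u-\zeta_p+\ii\zeta'_{p'}}{v_j}\Big|\leq12\ell_{j+1}.
\]
Taking real and imaginary parts, we see that the next pair has at most $26^2$ possible values. If $j\notin\cJ$, it has at most $K^2$. The total is at most $26^{2J}K^{2J/k}\leq2^{12J}$.
\end{proof}

\subsection{Fast windows and sockets}

We now fix the parameters. Let $\eta\in(0,1/100]$ be a constant depending only on $d$, to be chosen at the end. Put $k=\lceil12/\eta\rceil$ and $\varepsilon=\min(\varepsilon_0(k)/2,\eta/4)$. Suppose that \eqref{eq:H} holds with $N=f^{-\varepsilon}$ for arbitrarily small $f$. All the estimates below are for such $f$, small enough in terms of $d$ and $\eta$.

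Let $n=K^J$ be the largest power of $K$ that is at most $1/f$, and set
\[
E=\lceil n^\eta\rceil,\qquad S=E^{15},\qquad w=\text{the power of $2$ in }[E^{40},2E^{40}),\qquad\varrho=wE.
\]
Then $2^{12J}\leq E$, $20N\leq n^{\varepsilon_0}$, $N\log n\leq E^{1/2}$ and $\varrho=o(n^{1/2})$. Constants $C$ do not depend on $\eta$.

Lemma \ref{lem:spacers} provides $S$ heights, each with at least $\mu^{m'}E^{-C}$ spacers of a common length $m'\leq E^{16}$. Lemma \ref{lem:polygons} provides a length $m\leq\varrho$. Let $\Pi=x+\ii y$ be the projection to the plane. Let $\cP$ be the set of all rooted, oriented polygons $P=(P(0),\dots,P(m))$ with $P(0)=P(m)=0$ that lie in $\{z\leq0\}$ and whose projection has diameter at least $w$. Then $|\cP|\geq\mu^mE^{-C}$, and $\cP$ is invariant under the quarter turn of the $(x,y)$-plane.

A pair $(\omega,s)$ with $s\in[0;|\omega|-n]$ is a \emph{fast window} if $x_{s+n}-x_s\geq n/(20N)$ and, for $j=1$ and $j=2$,
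\begin{equation}\label{eq:local}
\begin{aligned}
x_a&<x_s-10nE^{j-1}&&\text{for }a<s-nE^j,\\
x_a&>x_{s+n}+10nE^{j-1}&&\text{for }a>s+n+nE^j .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:windows}
For some $\tau\in(\lambda(f),2f]$, the fast windows have weight at least $\cZ/(4N)$.
\end{lemma}

\begin{proof}
Write $R_j=10nE^{j-1}$ and $h_0=\lceil n/(20N)\rceil$. Consider the pairs $(\omega,r)$ of Lemma \ref{lem:levels}(1) with $M=R_2+D+n+1$. Let $\sigma_r$ be the last time at which $x\leq r$. Telescoping shows that $\sigma_{r+h}-\sigma_r\geq T$ for at most $h|\omega|/T$ levels $r\geq0$. Keep only the pairs such that $\sigma_{r+h_0}-\sigma_r<n$ and, for $j=1,2$,
\[
\sigma_{r+n+R_j}-\sigma_r<nE^j,\qquad\sigma_r-\sigma_{r-R_j-D}<nE^j,\qquad\dep(r-R_j)<D.
\]
Since $D\leq C_kn\log n$, the discarded weight is at most
\[
\cZ\Big(\frac1{10N}+\frac{C_k\log n}E+2f^{10}\Big)\leq\frac{\cZ}{4N}.
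\]
For a remaining pair put $s=\sigma_r$. Then $x_s=r$, so distinct pairs give distinct windows. The first two conditions give $x_{s+n}>r+h_0$ and the second line of \eqref{eq:local}. If $a<s-nE^j$, then the walk visits level $r-R_j-D$ after time $a$. As $\dep(r-R_j)<D$, this forces $x_a<r-R_j$, which is the first line.
\end{proof}

Fix this $\tau$. Let $(\omega,s)$ be a fast window and write $\zeta_a=\Pi\omega_a$. We apply the notions of the previous subsection to $(\zeta_s,\dots,\zeta_{s+n})$, with times shifted by $s$.

A \emph{socket} is a triple $(t,P,q)$, where $t$ is a smooth step, $P\in\cP$, $q\in\Z[\ii]$, and $q+\Pi P$ meets $\{\zeta_a:a\in I\}$. Here $I$ is the dyadic subinterval of $[s,s+n]$ of length $w$ that contains $[t,t+1]$.

Given a socket, choose $Q\in\Z^d$ with $\Pi Q=q$ such that $Q+P$ meets $\omega$, and move $Q$ in direction $e_3$ until the two are disjoint for the first time. This shows that there are $Q$, an index $c$ and a time $\tilde t$ such that
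\begin{equation}\label{eq:contact}
\Pi Q=q,\qquad(Q+P)\cap\omega=\emptyset,\qquad Q+P(c)=\omega_{\tilde t}+e_3 .
\end{equation}
The contact may occur on another strand of $\omega$, so $\tilde t$ need not be close to $t$. We call the socket \emph{late} if \eqref{eq:contact} has a solution with $\tilde t>t$, and in that case we fix one. Using \eqref{eq:local} with $j=1$ for the last inequality, a late socket satisfies
\begin{equation}\label{eq:socket}
|q-\zeta_t|\leq2\varrho,\qquad|q-\zeta_{\tilde t}|\leq\varrho,\qquad s\leq t<\tilde t\leq s+2nE .
\end{equation}

\begin{lemma}\label{lem:sockets}
There are a pattern $\bv$ and a set $\cF$ of fast windows of weight at least $\cZ/E^2$ with the following property. For every $(\omega,s)\in\cF$, the set $\Sigma(\omega,s)$ of late sockets with $t\in G_\bv(\zeta)$ has at least $nw^2|\cP|/E^2$ elements.
\end{lemma}

\begin{proof}
We first note that two lattice paths $\Gamma,\Gamma'$ in $\Z^2$, with displacements $u,u'$, have a difference set of size
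\begin{equation}\label{eq:det}
|\Gamma-\Gamma'|\geq|\det(u,u')| .
\end{equation}
Indeed, if $u,u'$ are linearly independent, then the periodic extension of $\Gamma$ crosses every lattice translate of the periodic extension of $\Gamma'$, and so shares a vertex with it. Hence $\Gamma-\Gamma'$ meets every coset of $\Z u+\Z u'$.

A fast window has at least $n/(40N)$ smooth steps by Lemma \ref{lem:smooth}. For each of them, $\zeta$ moves by at least $2^{-J}w$ across $I$, by \eqref{eq:speed}. By \eqref{eq:det}, for each $P\in\cP$, either $P$ or its quarter turn admits at least $2^{-J}w^2/\sqrt2$ values of $q$. So every fast window has at least $nw^2|\cP|/(120N2^J)\geq2nw^2|\cP|/E$ sockets.

Let $\rho$ be the half turn of the $(x,y)$-plane, and put $\omega^*_a=\rho(\omega_{|\omega|-a}-\omega_{|\omega|})$ and $s^*=|\omega|-s-n$. This defines a weight-preserving involution on fast windows. It induces a bijection on sockets, which sends those that are not late to late ones. Hence the fast windows with at least $nw^2|\cP|/E$ late sockets have weight at least $\cZ/(8N)$.

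The list in Lemma \ref{lem:patterns} has at most $E$ patterns. For each of these windows, one pattern accounts for a fraction at least $1/E$ of its late sockets. One pattern does so for a set of windows of weight at least $\cZ/(8NE)\geq\cZ/E^2$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $(\omega,s),(\omega',s')\in\cF$, and let $(t,P,q)$ and $(t',P',q')$ be independent and uniform in $\Sigma(\omega,s)$ and $\Sigma(\omega',s')$. For every $u\in\Z[\ii]$ and every function $U:\cP\to\Z[\ii]$,
\[
\PP(q-\ii q'=u)\leq\frac{E^{10}}{n^2},\qquad\PP\big(q=U(P)\big)\leq\frac{E^4}{nw}.
\]
\end{lemma}

\begin{proof}
If $q-\ii q'=u$, then $|\zeta_t-\ii\zeta'_{t'}-u|\leq4\varrho$. By Lemma \ref{lem:pairs} this leaves at most $C\varrho^2E$ pairs $(t,t')$, and for each of them at most $C\varrho^2$ pairs $(q,q')$. The first probability is thus at most $C\varrho^4E\cdot E^4/(nw^2)^2=CE^9/n^2$.

Applying Lemma \ref{lem:pairs} with $\zeta'=\zeta$ in the same way gives, for every $u$,
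\begin{equation}\label{eq:disc}
\big|\{t\in G_\bv(\zeta):|\zeta_t-u|\leq2\varrho\}\big|\leq(C\varrho^2E)^{1/2}\leq wE^2 .
\end{equation}
So at most $wE^2|\cP|$ sockets in $\Sigma(\omega,s)$ satisfy $q=U(P)$.
\end{proof}

\subsection{A stickbreak argument for two walks}

Take $(\omega,s),(\omega',s')\in\cF$, two sockets in $\Sigma(\omega,s)$ and two in $\Sigma(\omega',s')$. We label their data by the subscripts $1$ and $2$, with primes for $\omega'$.

Each socket gives two \emph{arms}. The outgoing arm steps from $\omega_{\tilde t}$ to $Q+P(c)$ and follows the orientation of $Q+P$ to its \emph{tip} $Q$. The incoming arm follows the orientation from $Q$ to $Q+P(c)$ and steps to $\omega_{\tilde t}$. Both lie weakly below the tip. If $\tilde t_1<\tilde t_2$, we form three \emph{blocks}:
\begin{itemize}
\item $\mathsf A$ is $\omega[0,\tilde t_1]$, followed by the outgoing arm of socket $1$;
\item $\mathsf B$ is the incoming arm of socket $1$, then $\omega[\tilde t_1,\tilde t_2]$, then the outgoing arm of socket $2$;
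\item $\mathsf C$ is the incoming arm of socket $2$, followed by $\omega[\tilde t_2,|\omega|]$.
\end{itemize}
The blocks $\mathsf A',\mathsf B',\mathsf C'$ are defined in the same way. Vertices inherited from $\omega$ or $\omega'$ are \emph{body vertices}, and those inherited from a polygon are \emph{arm vertices}.

Let $g(x,y,z,\dots)=(-y,x,-z,\dots)$, and let an arrow denote reversal of time. Given four spacers $\xi_1,\xi_2,\xi_1',\xi_2'$, define
\[
\chi=\mathsf A\circ\xi_1\circ g\overleftarrow{\mathsf B'}\circ(-\xi_2)\circ\mathsf C,\qquad
\chi'=\mathsf A'\circ\xi_1'\circ g\overleftarrow{\mathsf B}\circ(-\xi_2')\circ\mathsf C'.
\]
The projections of the blocks do not depend on the spacers. In $\chi$, the ends of the two spacers project to the two \emph{junctions}
\[
o_1=q_1,\qquad o_2=q_1+\ii(q_1'-q_2'),
\]
and the body vertices of the three blocks project respectively to
\begin{equation}\label{eq:positions}
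\zeta_a,\qquad o_1+\ii(\zeta'_a-q_2')=o_2+\ii(\zeta'_a-q_1'),\qquad o_2+\zeta_a-q_2 .
\end{equation}
The same holds in $\chi'$ with the two walks exchanged. We call the four sockets \emph{good} if:
\begin{itemize}
\item[(G1)] $\tilde t_1<\tilde t_2$, $\tilde t_1'<\tilde t_2'$, $|q_1-q_2|>2\varrho$ and $|q_1'-q_2'|>2\varrho$;
\item[(G2)] in each of $\chi$ and $\chi'$, no body vertex projects within distance $E^{16}$ of a junction;
\item[(G3)] each of $\chi$ and $\chi'$ has fewer than $S$ overlaps.
\end{itemize}
Here an \emph{overlap} is a pair of times with the same projection, at which we have either body vertices of different blocks, or a body vertex and an arm vertex.

\begin{lemma}\label{lem:good}
Four independent uniform sockets are good with probability at least $1/8$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:spread}, $\PP(|q_1-q_2|\leq2\varrho)\leq C\varrho^2E^4/(nw)=o(1)$. By \eqref{eq:socket}, this event contains $\{\tilde t_1=\tilde t_2\}$. So (G1) has probability $1/4-o(1)$ by symmetry. For (G2) and (G3) it suffices to consider $\chi$.

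Call a time $a$ of $\omega$ \emph{near} if $s-nE^2\leq a\leq s+n+nE^2$, and likewise for $\omega'$. Each walk has at most $3nE^2$ near times. We claim that on (G1) only near times matter. By \eqref{eq:socket}, the middle block uses only near times. That block, all the arms, and the discs in (G2) project within distance $3nE$ of $\zeta_s$. The last block is translated in the plane by
\begin{equation}\label{eq:shift}
|o_2-q_2|\leq|q_1-q_2|+|q_1'-q_2'|\leq3n .
\end{equation}
By \eqref{eq:local} with $j=1$, the first block of $\chi$ lies in $\{x\leq x_s+3nE\}$ and the last lies in $\{x\geq x_s-3nE\}$. By \eqref{eq:local} with $j=2$, body vertices whose times are not near lie in $\{x<x_s-9nE\}$ for the first block and in $\{x>x_s+9nE\}$ for the last. This proves the claim.

We now use first moments, summing the expressions \eqref{eq:positions} over all near times and not conditioning on (G1). An overlap between two given body vertices prescribes the value of $q_1-\ii q_2'$, or of $q_2-\ii q_1'$, or of the difference of these two independent variables. By Lemma \ref{lem:spread}, the expected number of such overlaps is at most $C(nE^2)^2E^{10}/n^2=CE^{14}$.

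Next, prescribe the position of a given body vertex relative to a given junction, as an arbitrary function of the four polygons. By \eqref{eq:positions}, after conditioning on three suitable sockets this is an event of the form $q=U(P)$ for the fourth. So it has probability at most $E^4/(nw)$. The position of an arm vertex relative to its junction is such a function. Hence the expected number of overlaps between body and arm vertices is at most $C\varrho\cdot nE^2\cdot E^4/(nw)=CE^7$, and the probability that (G1) holds and (G2) fails is at most $CE^{32}\cdot nE^2\cdot E^4/(nw)=o(1)$. Since $S=E^{15}$, Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:avoid}
For good sockets, one can choose four of the $S$ heights so that $\chi$ and $\chi'$ are self-avoiding for all spacers of length $m'$ with these heights.
\end{lemma}

\begin{proof}
By (G2), no polygon makes contact at its tip, so the arms are self-avoiding. Each block is self-avoiding by \eqref{eq:contact} and (G1).

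At a junction of $\chi$, one arm lies weakly below the bottom of the spacer. The other lies weakly above its top, because $g$ reflects $z$. So these three pieces form a self-avoiding walk. They project within distance $\varrho$ of the junction, so by (G1) they avoid the corresponding pieces at the other junction. The spacers avoid all body vertices by (G2).

Any remaining self-intersection of $\chi$ comes from an overlap between different blocks. Each overlap between the first two blocks forbids at most one height for $\xi_1$. Once that height is chosen, each overlap involving the last block forbids at most one height for $\xi_2$. By (G3), both heights can be chosen. The same argument applies to $\chi'$.
\end{proof}

Fix such heights for every good choice of sockets. An \emph{input} consists of two windows in $\cF$, four good sockets, and four spacers of length $m'$ with the chosen heights. Its \emph{output} is the pair of marked self-avoiding walks $((\chi,s),(\chi',s'))$.

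\begin{lemma}\label{lem:preimages}
Every output arises from at most $n^3E^C$ inputs.
\end{lemma}

\begin{proof}
Let $p$ be the time at which $\chi$ visits the copy of $\omega'_{\tilde t_1'}$, and $p'$ the time at which $\chi'$ visits the copy of $\omega_{\tilde t_1}$. By \eqref{eq:socket}, each of $\tilde t_1'-s'$, $p-s$ and $p'-s'$ lies in $[1;5nE]$. Specify these three numbers and the four contact indices $c$. There are at most $n^3E^C$ ways to do so.

We show that $\tilde t_1$ then has at most $E^C$ possible values. Define planar paths by $\hat\zeta=\Pi\chi$ and
\[
\hat\zeta'_a=\Pi\chi'_a\quad(a\leq\tilde t_1'),\qquad
\hat\zeta'_{\tilde t_1'+b}=\hat\zeta'_{\tilde t_1'}-\ii\,\Pi(\chi_{p-b}-\chi_p)\quad(0\leq b\leq p),
\]
extended by constants if necessary. Both are determined by what we have specified. The path $\hat\zeta$ agrees with $\zeta$ up to time $\tilde t_1$, and $\hat\zeta'$ agrees with $\zeta'$ up to time $\tilde t_2'$. Since the sockets are late and \eqref{eq:pattern} involves only the past, we have $t_1\in G_\bv(\hat\zeta)$ and $t_2'\in G_\bv(\hat\zeta')$, in the windows that start at $s$ and $s'$.

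By \eqref{eq:positions}, the known vector $u=\Pi\chi_p-\ii\hat\zeta'_{\tilde t_1'}$ equals $q_1-\ii q_2'$. So \eqref{eq:socket} gives
\[
\big|\hat\zeta_{t_1}-\ii\hat\zeta'_{t_2'}-u\big|\leq4\varrho .
\]
By Lemma \ref{lem:pairs}, there are at most $C\varrho^2E$ possibilities for $(t_1,t_2')$. The point $\zeta_{\tilde t_1}$ lies within distance $3\varrho$ of $\zeta_{t_1}$, so it has at most $C\varrho^2$ possible values. It is also the projection of an arm vertex. By (G3), $\tilde t_1$ is therefore one of the first $S$ times at which $\hat\zeta$ visits it. This leaves at most $E^C$ values for $(t_1,t_2',\tilde t_1)$.

The times $\tilde t_1,p,\tilde t_1',p'$ and the contact indices determine the decompositions of $\chi$ and $\chi'$ into bodies, arms and spacers. They therefore determine $\omega$, $\omega'$, the spacers, the polygons and the tips. Finally, by \eqref{eq:disc}, each of $t_2$ and $t_1'$ has at most $wE^2$ possible values.
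\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
We have $|\chi|+|\chi'|=|\omega|+|\omega'|+4(m+m'+2)$. Since $\tau\leq2f\leq2/n$ and $m,m'\leq n$, it follows from \eqref{eq:shift} that
\[
W(\chi)W(\chi')\geq c\mu^{-4(m+m')}W(\omega)W(\omega').
\]
Summing over inputs and using Lemmas \ref{lem:sockets} and \ref{lem:good}, we obtain
\[
\sum_{\text{inputs}}W(\chi)W(\chi')\geq c\mu^{-4(m+m')}\Big(\frac{\cZ}{E^2}\Big)^2\Big(\frac{nw^2|\cP|}{E^2}\Big)^4\big(\mu^{m'}E^{-C}\big)^4\geq\cZ^2n^4E^{-C}.
\]
By Lemma \ref{lem:preimages} and the definition of $\cZ$, the same sum is at most $\cZ^2n^3E^C$. Hence $n\leq E^{C_0}=\lceil n^\eta\rceil^{C_0}$, where $C_0$ depends only on $d$. With $\eta=\min(1/100,1/(2C_0))$, this is false for large $n$. So \eqref{eq:H} with $N=f^{-\varepsilon}$ fails for all small $f$.
\end{proof}

\begin{remark}
The third dimension is what allows Lemma \ref{lem:avoid} to remove the overlaps. In the plane every overlap is a self-intersection, and we do not know how to remove them at a cost polynomial in their number.
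\end{remark}

\section{Proof of Theorem \ref{thm:free2}}\label{sec:plane}

Let $d=2$. We use two coordinate systems, $(h,X)=(x,y)$ and $(h,X)=(x+y,x-y)$. In both, a step changes each coordinate by at most $1$, and there are lattice symmetries that negate either coordinate or exchange the two. Section \ref{sec:prelim} therefore applies with $h$ in place of $x$, and bridges, levels and zigzags now refer to $h$.

For an irreducible bridge, write $L$ for its length and $(H,X)$ for its displacement. Give it mass $\nu=\mu^{-L}$, and write $\nu[\,\cdot\,]$ for the integral over $\iSAB$. For small $f$, put
\[
\alpha=\frac{\Lambda(fh)}f=\frac{\Lambda(fX)}f,\qquad\beta=\frac{\Lambda(f(h+X))}f,\qquad\kappa=\frac{2\alpha+\beta}3,
\]
\[
\delta=f^{1/20},\qquad D=\lceil f^{-11/10}\rceil,\qquad R=f^{-7/2}.
\]
By convexity and symmetry, $0\leq\alpha\leq\kappa\leq\beta$.

\subsection{Unfolding irreducible bridges}

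The distinction between deep and shallow zigzags below is modelled on \cite[Proposition 3.2]{DCH}. We need only one round of unfolding.

\begin{lemma}\label{lem:fastirr}
For $L>R$, the irreducible bridges of length $L$ with $H+X\geq(\kappa+3\delta)L$ have mass at most $3\exp(-f^{17/5}L)$.
\end{lemma}

\begin{proof}
Call a level $r\in[1;H-1]$ \emph{shallow} if $\dep(r)<D$. By irreducibility, the cut at such a level is a zigzag. We distinguish three cases and bound the mass of each by $\exp(-f^{17/5}L)$.

\smallskip\noindent\textbf{Case 1: $X\geq(\alpha+\delta)L$.} By \eqref{eq:fekete} with $\phi=fX$, these bridges have mass at most $e^{-\delta fL}$.

\smallskip\noindent\textbf{Case 2: at least $\delta L$ shallow levels.} For each such bridge $\gamma$, fix a set $Y(\gamma)$ of at least $\delta L/(10D)$ shallow levels at mutual distances at least $10D$. For $U\subset Y(\gamma)$, let $\gamma^U$ be obtained by unfolding the cuts at the levels in $U$. Both ends of every unfolded zigzag are interior renewal times of $\gamma^U$.

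We claim that there are no interior renewal times far from these. Let $(i,j)$ and $(i',j')$ be consecutive unfolded zigzags, and let $a\in[j;i']$ be a renewal time of $\gamma^U$. If $h(\gamma_i)\leq h(\gamma_a)<h(\gamma_{j'})$, then $a$ is a renewal time of $\gamma$, which is impossible. So $h(\gamma_a)$ is at distance less than $D$ from $h(\gamma_j)$ or from $h(\gamma_{i'})$. The same reasoning applies before the first unfolded zigzag and after the last.

The interior renewal levels of $\gamma^U$ therefore form exactly $|U|$ clusters, each of diameter less than $3D$, separated by gaps greater than $3D$. Choosing two renewal times in each cluster recovers $(\gamma,U)$. So a bridge $\gamma^U$ determines $|U|$ and arises from at most $(9D^2)^{|U|}$ pairs $(\gamma,U)$. This gives
\[
\sum_\gamma\Big(1+\frac1{9D^2}\Big)^{|Y(\gamma)|}=\sum_\gamma\sum_{U\subset Y(\gamma)}(9D^2)^{-|U|}\leq b_L\leq\mu^L .
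\]
The mass in this case is thus at most $\exp(-\delta L/(100D^3))$.

\smallskip\noindent\textbf{Case 3: neither of the above.} Unfold all zigzags of depth at least $D$. There are at most $L/D$ of them, and they cover every level in $[1;H-1]$ that is not shallow. Their depths therefore sum to at least $H-1-\delta L-L/D\geq H-2\delta L$. The unfolded bridge has the same $X$, and its span $H'$ satisfies
\[
H'+X\geq3(H+X)-2X-4\delta L\geq(\beta+3\delta)L .
\]
By \eqref{eq:fekete}, at most $\mu^Le^{-3\delta fL}$ bridges satisfy this. Each has at most $\sum_{j\leq2L/D}\binom Lj\leq(eD)^{2L/D}\leq e^{\delta fL}$ preimages. So the mass is at most $e^{-2\delta fL}$.
\end{proof}

\subsection{Deducing Theorem \ref{thm:free2}}

\begin{proposition}\label{prop:step}
In either coordinate system, $\Lambda(f^4(h+X))\leq f^4(\kappa+5\delta)$ for all small $f$.
\end{proposition}

\begin{proof}
Put $f'=f^4$. By Lemma \ref{lem:kesten}, we must show that $\nu[F]\leq1$, where
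\[
F=\exp\big(f'(H+X)-f'(\kappa+5\delta)L\big).
\]
Let $Y=H-\alpha L$ if $L\leq R$, and $Y=-\delta L$ otherwise. Lemma \ref{lem:kesten} gives $\nu[1]\leq1$ and $\nu[e^{f(H-\alpha L)}]\leq1$, so $\nu[e^{fY}]\leq1+e^{-\delta fR}$. By convexity, $\nu[e^{f'Y}]\leq1+e^{-\delta fR}$ as well.

On $\{L\leq R\}$, reflection symmetry lets us replace $e^{f'X}$ by $\cosh(f'X)\leq e^{f'^2RL/2}\leq e^{\delta f'L}$. After this replacement $F\leq e^{-\delta f'}e^{f'Y}$, since $\kappa\geq\alpha$. The same bound holds when $L>R$ and $H+X<(\kappa+3\delta)L$. For the other bridges we use $F\leq e^{2f'L}$ and Lemma \ref{lem:fastirr}. Altogether,
\[
\nu[F]\leq e^{-\delta f'}+e^{-\delta fR}+3\sum_{L>R}\exp\big((2f^4-f^{17/5})L\big).
\]
The last two terms tend to $0$ faster than any power of $f$, so $\nu[F]\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free2}]
Let $a(f)=\Lambda(2fx)/(2f)$ and $b(f)=\Lambda(f(x+y))/f$. Both are nondecreasing, and $\lambda(f)/f\leq a(f)$. Proposition \ref{prop:step}, applied in the two coordinate systems, gives
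\[
b(f^4)\leq\frac{2a(f)+b(f)}3+5f^{1/20},\qquad a(f^4)\leq\frac{a(f)+b(f)}3+5f^{1/20}.
\]
Hence $\psi=\sqrt2\,a+b$ satisfies
\[
\psi(f^4)\leq\frac{1+\sqrt2}3\,\psi(f)+Cf^{1/20}\leq4^{-1/7}\psi(f)+Cf^{1/20}.
\]
Fix a small $f_0$ and put $f_j=f_0^{4^j}$. Since $\sum_j4^{j/7}f_j^{1/20}<\infty$, iteration gives $\psi(f_j)\leq C4^{-j/7}$. As $\log(1/f_j)=4^j\log(1/f_0)$ and $\psi$ is nondecreasing, $\psi(f)\leq C(\log(1/f))^{-1/7}$ for all $f\leq f_0$.
\end{proof}

\noindent\textbf{AI declaration.} This article, including its proofs, was produced by an AI system.

\end{document}
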